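\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
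\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sR}{\mathsf{R}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ivol}{Ivol}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\heading}[1]{\par\vspace{0.5cm}{\textbf{\sffamily #1.}}}
\newenvironment{steps}
 {\begin{enumerate}[label=\textsl{Step} \arabic*., wide=13pt, itemsep=10pt]}
 {\end{enumerate}}

\title[Log Calabi--Yau Fibrations with Polarized Generic Fibers]
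{Boundedness of Log Calabi--Yau Fibrations with Polarized Generic Fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study log Calabi--Yau fibrations over bounded bases when no relatively ample divisor of bounded degree is given. For arbitrary fibers, we characterize boundedness by the degree of a multisection and the position of the relative nef cone on a general fiber. We show that an ample divisor of bounded volume on the generic fiber is enough when the fibers are curves, surfaces, abelian varieties or irreducible symplectic manifolds, and we reduce the other cases to the cone and abundance conjectures. The main tool is that a crepant model which leaves the generic fiber unchanged deforms with the fibration, even where the Picard number jumps. In particular, in every dimension $d$, good minimal models of Kodaira dimension $d-1$ with fixed Iitaka volume and a multisection of bounded degree are bounded.
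\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Varieties are defined over $\bC$ unless another ground field is named. An \textit{integral divisor} is a Weil divisor that is $\bQ$-Cartier. The generic fiber of a fibration $X\to Z$ is written $X_\eta$, and $F$ stands for a general closed fiber.
\vspace*{10pt}

The minimal model program is expected to produce three kinds of varieties. Two of them are known to be bounded once their natural invariants are fixed: canonically polarized varieties \cite{HMX18}, and Fano varieties and their fibrations \cite{Bir21,Bir24}. The third kind consists of Calabi--Yau varieties and their fibrations, which have no preferred ample divisor. Birkar \cite{Bir23} bounds the klt Calabi--Yau varieties that carry an ample integral divisor of bounded volume.

For a fibration $f\colon X\to Z$ with $K_X\sim_{\bQ,Z}0$, one bounds the base and the degree of $K_X$, and one asks for an $f$-ample integral divisor of bounded volume on $F$. Fibrations over curves are treated by Hashizume and Hattori \cite{HH25}. Over any base, Jiang, Jiao and Zhu \cite{JJZ25} prove that $X$ is bounded in codimension one, and that it is bounded if $h^1(F,\cO_F)=0$. H.~Zhu \cite{Zhu26} has recently removed this last assumption.

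Relative ampleness is a condition on every fiber, and a flop in a special fiber destroys it. For instance, a multisection of an elliptic fibration is ample on the generic fiber, but it need not be relatively nef. For minimal models with an elliptic Iitaka fibration and a multisection of bounded degree, Filipazzi \cite{Fil24} obtains boundedness in codimension one, and Filipazzi, Hacon and Svaldi \cite{FHS25} obtain boundedness in dimension three. In higher dimension, the passage from birational boundedness to boundedness in \cite{FHS25,EFGMS25} uses the vanishing of $H^1(X,\cO_X)$ and $H^2(X,\cO_X)$, which keeps the Picard number constant in families.

We ask what remains true when the polarization is given on the generic fiber alone. The following statement is the case $B=0$ of Theorems \ref{thm:criterion} and \ref{thm:generic}.

\begin{thm}\label{thm:toy}
Let $d\in\bN$ and $v,r,\epsilon\in\bR^{>0}$. Consider the $\epsilon$-lc projective varieties $X$ of dimension $d$ with the following properties:
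\begin{enumerate}
\item there is a contraction $f\colon X\to Z$ with $K_X\sim_{\bQ,Z}0$,
\item there is a very ample divisor $H$ on $Z$ such that $H^{\dim Z}\le r$ and $f^*H-K_X$ is pseudo-effective,
\item $X_\eta$ carries an ample integral divisor $A$ with $\vol(A)\le v$, and
\item at least one of the following holds:
\begin{enumerate}
\item $\dim F\le2$, or $F$ is an abelian variety or an irreducible symplectic manifold,
\item $X_\eta$ has Picard number one,
\item some $f$-nef $\bR$-divisor $L$ has $\vol(L|_F)\ge1$ and $\vol((L+A)|_F)\le v$.
\end{enumerate}
\end{enumerate}
These varieties form a bounded family.
\end{thm}

Up to changing $v$, the hypothesis of \cite{JJZ25,Zhu26} is the special case of (4c) in which $A$ extends to an $f$-ample divisor and $L$ is a multiple of it. In cases (4a) and (4b), no positivity at all is required on the special fibers.

Even where the cone conjecture is known, birational boundedness does not imply boundedness. There are unbounded sets of Du Val K3 surfaces that are birationally bounded \cite{San23}. The difficulty is that special members of a family can have crepant models which the general member does not have. Most of this paper is spent showing that this cannot happen as long as the generic fiber of $f$ is left unchanged.

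\heading{Generically polarized log Calabi--Yau fibrations}
We now set up the statements for pairs.

\begin{definition}
Let $d\in\bN$ and $v,r,\epsilon\in\bR^{>0}$, and let $\Phi\subset[0,1]\cap\bQ$ be a finite set.
\begin{enumerate}
\item A \textit{$(d,\Phi,r,\epsilon)$-log Calabi--Yau fibration} $f\colon(X,B)\to(Z,H)$ is given by
\begin{itemize}
\item a projective $\epsilon$-lc pair $(X,B)$ of dimension $d$ with coefficients in $\Phi$,
\item a contraction $f\colon X\to Z$ with $K_X+B\sim_\bQ f^*N$, and
\item a very ample $H\ge0$ with $H^{\dim Z}\le r$ and $H-N$ pseudo-effective.
\end{itemize}
\item It is \textit{generically $v$-polarized} if $X_\eta$ carries an ample integral divisor $A$ with $\vol(A)\le v$.
\end{enumerate}
\end{definition}

Boundedness of a set of such fibrations is defined in \S\ref{sec:bounded}. It implies that the pairs $(X,B+f^*H)$ are log bounded. A \textit{multisection of degree $m$} is the closure of a closed point of degree $m$ of $X_\eta$.

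\heading{Boundedness}
The first result applies to all fibers. It does not ask for any integral polarization on $X$, or even on $X_\eta$.

\begin{thm}\label{thm:criterion}
Fix $d,\Phi,v,r,\epsilon$. Consider the $(d,\Phi,r,\epsilon)$-log Calabi--Yau fibrations $f\colon(X,B)\to(Z,H)$ such that
\begin{enumerate}
\item there are an $f$-nef $\bR$-divisor $L$ on $X$ and an ample integral divisor $A_F$ on a very general fiber $F$ with
\[\vol(L|_F)\ge1\qquad\text{and}\qquad\vol(L|_F+A_F)\le v,\]
\item $f$ has a multisection of degree at most $v$, or $h^1(F,\cO_F)=0$.
\end{enumerate}
These fibrations form a bounded set. Conversely, every bounded set of $(d,\Phi,r,\epsilon)$-log Calabi--Yau fibrations satisfies \textup{(1)} and \textup{(2)} for some $v$.
\end{thm}

If $A_F$ comes from $X_\eta$, then (2) holds automatically after enlarging $v$, by Theorem \ref{thm:Birkar}. So Theorem \ref{thm:criterion} contains \cite[Theorem 1.7]{JJZ25} and \cite[Theorem 1.3]{Zhu26}. For many fibers the divisor $L$ can be dropped.

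\begin{thm}\label{thm:generic}
Fix $d,\Phi,v,r,\epsilon$. The generically $v$-polarized $(d,\Phi,r,\epsilon)$-log Calabi--Yau fibrations satisfying one of the following conditions form a bounded set:
\begin{enumerate}
\item $X_\eta$ has Picard number one,
\item $\dim F\le2$,
\item $F$ is an abelian variety,
\item $F$ is an irreducible symplectic manifold.
\end{enumerate}
\end{thm}

Case (4) uses the hyperk\"ahler SYZ conjecture. It has been known for some time for the four known deformation types, and it is proved in general in the recent preprints \cite{EM26,OAI26}.

To discuss the remaining fibers, we name the models that have to be controlled.

\begin{definition}
A \textit{klt Calabi--Yau fibration} $(V,B_V)\to Z$ is a contraction of normal quasi-projective varieties together with a klt $\bQ$-boundary $B_V$ such that $K_V+B_V\sim_{\bQ,Z}0$. A \textit{crepant model} of it is a klt Calabi--Yau fibration $(X,B)\to Z$ with a birational map $V\dashrightarrow X$ over $Z$ that preserves all log discrepancies. The model is a \textit{vertical modification} if this map is an isomorphism on generic fibers.
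\end{definition}

The cone conjecture \cite{Kaw97,Tot10} and the abundance conjecture, both over the field $\bC(Z)$, predict the following property of every klt Calabi--Yau fibration.
\begin{itemize}
\item[(C)] There is a cone spanned by finitely many semi-ample divisors on $V_\eta$ whose translates under $\Aut(V_\eta,B_{V,\eta})$ cover the ample cone of $V_\eta$.
\end{itemize}

\begin{thm}\label{thm:equivalence}
For each $n\in\bN$, the following are equivalent.
\begin{enumerate}
\item For all $d,\Phi,v,r,\epsilon$, the generically $v$-polarized $(d,\Phi,r,\epsilon)$-log Calabi--Yau fibrations of relative dimension $n$ form a bounded set.
\item For each single projective klt Calabi--Yau fibration of relative dimension $n$, its vertical modifications form a bounded set.
\end{enumerate}
Both are true if \textup{(C)} holds in relative dimension $n$.
\end{thm}

Thus no problem of uniformity in families is left. We do not settle the problem for a single fibration.

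\begin{ques}
Does Theorem \ref{thm:equivalence}(2) hold for $n\ge3$? Does it hold when $F$ is a strict Calabi--Yau threefold of Picard number at least two?
\end{ques}

\heading{Deformation of vertical modifications}
The three theorems above rest on the next one, which has no cohomological hypothesis.

\begin{thm}\label{thm:deform}
Let $(\cV,\cB)\to\cZ$ be a klt Calabi--Yau fibration and let $\cZ\to S$ be a contraction. After replacing $S$ by a finite \'etale cover of a dense open subset, the following holds for every closed point $s\in S$: each vertical modification of $(\cV_s,\cB_s)\to\cZ_s$ is the fiber over $s$ of a vertical modification of $(\cV,\cB)\to\cZ$.
\end{thm}

This fails for arbitrary crepant models. Take $\cZ=S$ and the family of smooth quartic surfaces. The quartics that contain a smooth rational curve are dense in $S$, and the contraction of that curve does not extend over the family.

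\heading{Boundedness of good minimal models}
For an Iitaka fibration, the conditions on the base and on the singularities follow from fixing the Iitaka volume.

\begin{cor}\label{cor:minimal}
Let $d\in\bN$ and $u,v\in\bQ^{>0}$, and let $\Phi\subset[0,1]\cap\bQ$ be a DCC set. Consider the projective klt pairs $(X,B)$ of dimension $d$ with coefficients in $\Phi$ such that
\begin{enumerate}
\item $K_X+B$ is semi-ample, with contraction $f\colon X\to Z$, and $\Ivol(K_X+B)=u$,
\item $X_\eta$ carries an ample integral divisor of volume at most $v$, and
\item one of the four conditions of Theorem \ref{thm:generic} holds.
\end{enumerate}
These pairs are log bounded. In particular, this applies if $\kappa(K_X+B)=d-1$ and $f$ has a multisection of degree at most $v$.
\end{cor}

The last statement extends the threefold theorem of \cite{FHS25} to klt pairs of any dimension.

\heading{Sketch of proof}
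By \cite[Theorem 3.1]{JJZ25}, a generically polarized fibration is a vertical modification of a fiber of one of finitely many families. Theorem \ref{thm:deform} makes it a fiber of a vertical modification of the total space. We count the latter by Kawamata's translation argument \cite{Kaw97} and by finiteness of ample models, in the manner of Li and Zhao \cite{LZ22,Li23}.

For Theorem \ref{thm:deform}, let $X$ be a vertical modification of $\cV_s$. We look for a relatively ample class on $X$ that extends over $S$. The obstruction to extending a class is a holomorphic $2$-form on the nearby members of the family. If this form vanishes on $F$, then Koll\'ar's torsion-freeness theorem shows that the class does extend modulo numerical equivalence over $\cZ_s$; see Lemma \ref{lem:Hodge}. Related Hodge-theoretic arguments for birational morphisms appear in \cite[\S12]{KM92}.

The $2$-forms that do not vanish on $F$ single out some factors of the Beauville--Bogomolov decomposition of $F$, which we call active. An age computation of Reid--Tai type (compare \cite{KL09}) shows that no divisor on $X$ has monodromy on the active factors; see Lemma \ref{lem:inertia}. We deduce that a quasi-\'etale cover of $X$ has a morphism to the product of the active symplectic factors and a universal abelian variety. The latter is needed because an active abelian factor may vary, as one sees from the non-rigid families of \cite{Fal83}. It follows that the active part of a relative polarization can be exchanged for any other ample class; see Corollary \ref{cor:exchange}. We exchange it for one that extends over $S$, and we finish with a fiberwise minimal model program as in \cite{dFH11,FHS25}.

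\heading{Structure of the paper}
\S\ref{sec:prelim} collects conventions and quoted results. \S\ref{sec:finite} counts the vertical modifications of one fibration. \S\ref{sec:active} studies the active factors, and \S\ref{sec:deform} proves Theorem \ref{thm:deform}. Theorems \ref{thm:criterion}, \ref{thm:generic} and \ref{thm:equivalence} are proved in \S\ref{sec:proofs}, and Corollary \ref{cor:minimal} in \S\ref{sec:minimal}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and conventions}
\begin{enumerate}
\item A \textit{contraction} is a projective morphism $f\colon X\to Z$ of normal varieties with $f_*\cO_X=\cO_Z$. A divisor is \textit{vertical} if it does not dominate $Z$.
\item The log discrepancy of a prime divisor $E$ over $X$ is $a(E,X,B)$. A pair is \textit{terminal} if $a(E,X,B)>1$ for every exceptional $E$.
\item A finite morphism is \textit{quasi-\'etale} if it is \'etale in codimension one.
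\item A \textit{form} on a normal variety is a regular form on its smooth locus. On a klt pair, forms extend to every resolution \cite{GKKP11}.
\item If $X\to Z$ has relative dimension $n$, then $L^n$ means the self-intersection number of $L$ on the generic fiber.
\item If $D\sim_\bQ f^*N$ with $f$ a contraction and $N$ ample, then $\Ivol(D)=N^{\dim Z}$.
\end{enumerate}

\subsection{Crepant models}
Let $(X,B)\to Z$ be a klt Calabi--Yau fibration. The following facts come from \cite{BCHM10}, the negativity lemma and the base point free theorem.
\begin{enumerate}[label=(M\arabic*)]
\item There is a $\bQ$-factorial terminal crepant model $(W,B_W)\to(X,B)$, which we call a \textit{terminal model}. The map from $W$ to any crepant model extracts no divisor.
\item An $\bR$-divisor that is nef and big over $Z$ is semi-ample over $Z$. If $X$ is $\bQ$-factorial and $L$ is a $\bQ$-divisor big over $Z$, then some $L$-MMP over $Z$ ends with a semi-ample model. Its steps and the ample model of $L$ are crepant models. The ample model depends only on the numerical class of $L$ over $Z$.
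\item Let $Y$ be normal and projective over $Z$, and let $Y\dashrightarrow X$ be a birational map over $Z$ that extracts no divisor. For a $\bQ$-Cartier divisor $L$ on $X$, write $L_Y$ for its pullback to $Y$. If $L$ is ample over $Z$, then $X$ is the ample model of $L_Y$, and $L_Y$ is \textit{movable} over $Z$: its relative stable base locus has codimension at least two. Every $\bQ$-Cartier divisor on $Y$ that is numerically trivial over $Z$ has the form $P_Y$ with $P\equiv_Z0$.
\end{enumerate}

Over a small neighborhood $U$ of any point of $Z$, there is a rational $m$-canonical form $\Omega$ with $\Div(\Omega)=-mB$. For a divisorial valuation $w=c\cdot\ord_E$ of any function field on which $\Omega$ is an $m$-canonical form, put
\begin{equation}\label{eq:aOmega}
a_\Omega(w)=c\Bigl(1+\frac1m\ord_E\Omega\Bigr).
\end{equation}
By the Hurwitz formula, $a_\Omega$ does not change when $w$ is extended to a finite extension of the field. If $E$ is a divisor over $X$ whose center on $Z$ meets $U$, then $a_\Omega(\ord_E)=a(E,X,B)$.

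\subsection{Automorphisms of the generic fiber}

\begin{lem}\label{lem:aut}
Let $(X,B)\to Z$ be a klt Calabi--Yau fibration.
\begin{enumerate}
\item Every automorphism of $(X_\eta,B_\eta)$ preserves the log discrepancies of $(X,B)$.
\item $\sA=\Aut^0(X_\eta,B_\eta)$ is an abelian variety of dimension $h^1(X_\eta,\cO)$. For an ample Cartier divisor $D$ on $X_\eta$, the map
\[\varphi_D\colon\sA\to\Pic^0(X_\eta),\qquad a\mapsto a^*D-D,\]
is an isogeny.
\end{enumerate}
\end{lem}

\begin{proof}
An automorphism multiplies $\Omega$ by a rational function on $Z$. Since $(F,B_F)$ is klt, the measure that $\Omega$ induces on $F$ has finite mass. So this function has absolute value one and is constant. This proves (1).

For the first assertion of (2), see \cite[\S4]{Amb05} and \cite{Xu20}. The kernel of $\varphi_D$ preserves an ample line bundle, so it is affine. It is also proper, hence finite.
\end{proof}

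\subsection{Bounded families}\label{sec:bounded}
A set of fibrations $(X,B)\to(Z,H)$ is \textit{bounded} if there are finitely many morphisms $(\cX,\cB)\to\cZ\subset\bP^e\times S$, projective over schemes $S$ of finite type, such that each member is isomorphic to a fiber over a closed point of some $S$. Here $Z$ is embedded by $|H|$.

The next theorem combines \cite[Corollaries 1.4 and 1.6]{Bir23}, the bound on Cartier indices in \cite[Theorem 1.10]{HLQ23}, and effective very ampleness \cite{Kol93}.

\begin{thm}\label{thm:Birkar}
Given $n,\Phi,v$, there is $m\in\bN$ with the following property. Let $(F,B_F)$ be a projective klt pair of dimension $n$ with coefficients in $\Phi$ and $K_F+B_F\sim_\bQ0$.
\begin{enumerate}
\item If $D$ is a big integral divisor, then $|mD|$ defines a birational map.
\item If $A$ is an ample integral divisor with $\vol(A)\le v$, then $mA$ is very ample and $(F,B_F)$ lies in a fixed log bounded family.
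\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem 3.1]{JJZ25}}]\label{thm:JJZ}
Given $d,\Phi,v,r,\epsilon$, there are $l\in\bN$ and a bounded set of couples with the following property. Let $(X,B)\to(Z,H)$ be a $(d,\Phi,r,\epsilon)$-log Calabi--Yau fibration, and let $A$ be an integral divisor that is ample over $Z$ with $\vol(A|_F)\le v$. Then there are a $\bQ$-factorial variety $h\colon V\to Z$, isomorphic to $X$ in codimension one over $Z$, and an effective integral divisor $J$ on $V$, such that
\begin{enumerate}
\item $(V,\Supp(B_V+h^*H_Z+J))$ belongs to the bounded set, where $B_V$ is the strict transform of $B$ and $H_Z\in|6dH|$ is general, and
\item $J\equiv lA_V$ on the generic fiber.
\end{enumerate}
\end{thm}

\section{Vertical modifications of a single fibration}\label{sec:finite}

The following is a variant of the reductions in \cite{Kaw97,LZ22,Li23}.

\begin{prop}\label{prop:finite}
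Let $(V,B_V)\to Z$ be a klt Calabi--Yau fibration. Let $D_1,\dots,D_k$ be Cartier divisors on $V_\eta$ that are all big or all semi-ample, and let $\cC\subset N^1(V_\eta)$ be the cone they span. Consider the vertical modifications that carry a relatively ample $\bQ$-divisor whose class on $V_\eta$ lies in $\Aut(V_\eta,B_{V,\eta})\cdot\cC$. They form finitely many isomorphism classes of pairs over $Z$.
\end{prop}

\begin{proof}
\begin{steps}
\item We choose finitely many divisors on a terminal model $W$ of $V$.

Let $\sR$ be the quotient of $N^1(W/Z)_\bQ$ by the span of the vertical divisors. Pulling back and taking closures gives a linear map $\iota\colon\Pic(V_\eta)_\bQ\to\sR$. For a rational point $a$ of $\sA=\Aut^0(V_\eta,B_{V,\eta})$, the formula $\psi_a(D)=\iota(a^*D-D)$ defines an element
\[\psi_a\in\Hom(N^1(V_\eta)_\bQ,\sR),\]
which is additive in $a$. This space has finite dimension, so there are $a_1,\dots,a_p$ such that every $\psi_a$ is a rational combination of the $\psi_{a_i}$. For $I\subset\{1,\dots,p\}$, put $a_I=\sum_{i\in I}a_i$.

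For each $I$ and $j$, choose an effective $\bQ$-divisor that is $\bQ$-linearly equivalent to $a_I^*D_j$, and take the closure in $W$ of its pullback. Choose also finitely many effective vertical divisors whose non-negative combinations fill the span of the vertical divisors in $N^1(W/Z)$. This is possible because a vertical divisor becomes effective after adding a pullback from $Z$. Call all these divisors $E_1,\dots,E_q$.

\item We show that each modification $X$ in question is the ample model of a non-negative combination of the $E_i$.

Let $L$ be the given divisor on $X$. By Lemma \ref{lem:aut}(1), we may compose $V\dashrightarrow X$ with any automorphism of $(V_\eta,B_{V,\eta})$. So we may assume that $L\equiv D=\sum c_jD_j$ on $V_\eta$, with $c_j\in\bQ^{\ge0}$. Since $D$ is ample, Lemma \ref{lem:aut}(2) gives
\[\iota(L)=\iota(D)+\textstyle\sum r_i\psi_{a_i}(D),\qquad r_i\in\bQ.\]
After translating by $-\sum\lfloor r_i\rfloor a_i$, we have $0\le r_i<1$. Then $\iota(L)$ is a convex combination of the classes $\iota(a_I^*D)$. Hence $L_W\equiv_Z\sum e_iE_i$ with $e_i\in\bQ^{\ge0}$. By (M2) and (M3), $X$ is the ample model of $\sum e_iE_i$.

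\item We count these ample models.

Choose a rational $\delta>0$ such that $(W,B_W+\delta\sum E_i)$ is klt. For real numbers $0\le e_i\le\delta$, the divisor $K_W+B_W+\sum e_iE_i$ is big or semi-ample on the generic fiber. So this klt pair has a good minimal model over a dense open subset of $Z$. It then has one over $Z$, by \cite[Theorem 1.1]{HX13} and its version for real boundaries \cite[Theorem 1.2]{Has19}. A rational polytope of pairs that all have good minimal models gives only finitely many ample models \cite[Theorem 5.1]{MZ23}. The variety $X$ is one of them, and its boundary is the pushforward of $B_W$.\qedhere
\end{steps}
\end{proof}

\begin{cor}\label{cor:finite}
The vertical modifications of a klt Calabi--Yau fibration $(V,B_V)\to Z$ form finitely many isomorphism classes of pairs over $Z$ in each of the following cases:
\begin{enumerate}
\item \textup{(C)} holds,
\item $\dim F\le2$,
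\item $F$ is an abelian variety,
\item $F$ is an irreducible symplectic manifold.
\end{enumerate}
\end{cor}

\begin{proof}
Case (1) follows from Proposition \ref{prop:finite}.

In case (2), let $W$ be a terminal model. By \cite[Theorem 1.2]{MS24}, the effective movable cone of $W$ over $Z$ has finitely many Mori chambers and faces up to the pseudo-automorphisms of $(W,B_W)$ over $Z$. We conclude by (M3).

In cases (3) and (4) the boundary is vertical, and we check (C). In case (3), $V_\eta$ is a torsor under an abelian variety $T$ over $\bC(Z)$. Its ample cone is the cone of positive symmetric elements of $\End(T)_\bR$. By Ash's reduction theory \cite[Chapter II]{AMRT10}, applied as in \cite{PS12}, it is covered by the translates of a rational polyhedral cone of nef classes under any subgroup of finite index in $\End(T)^\times$. This uses only that $\End(T)$ is an order in a semisimple algebra with a positive involution, so the ground field plays no role. A rational nef class is the pullback of an ample class from a quotient of $V_\eta$ by an abelian subvariety, so it has a semi-ample representative. Finally, a closed point of degree $m$ gives a morphism $\mu\colon V_\eta\to T$ with $\mu(x+a)=\mu(x)+ma$. A unit $1+m\psi$ is then the linear part of the automorphism $x\mapsto x+\psi(\mu(x))$. So $\Aut(V_\eta)$ maps onto a subgroup of finite index in $\End(T)^\times$.

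In case (4), $\Aut(V_\eta)$ has a rational polyhedral fundamental domain on the convex hull of the rational nef classes, by Takamatsu's cone theorem over fields of characteristic zero \cite{Tak21}. Nef line bundles on irreducible symplectic manifolds are semi-ample \cite{EM26,OAI26}, and semi-ampleness may be checked after a field extension.
\end{proof}

\section{The active factors of the generic fiber}\label{sec:active}

\subsection{Splittings}
We need a Galois form of the Beauville--Bogomolov decomposition of the generic fiber.

\begin{definition}
A \textit{splitting} of a klt Calabi--Yau fibration $(V,B_V)\to Z$ is given by a smooth dense open subset $Z^\circ\subset Z$, a connected finite \'etale cover $Z'\to Z^\circ$, a fiber product of flat projective families
\[\widetilde V=T\times_{Z'}M_1\times_{Z'}\cdots\times_{Z'}M_p\times_{Z'}Q,\]
and a quasi-\'etale Galois cover $\widetilde V\to V\times_ZZ^\circ$ over $Z^\circ$ with group $G$, such that:
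\begin{enumerate}
\item the action of $G$ is induced by actions on $Z'$, $T$, $Q$ and $\coprod M_i$, and the pullback of $B_V$ comes from $Q$;
\item $T$ is an abelian scheme, whose zero section need not be preserved by $G$;
\item each fiber of $M_i$ has canonical singularities and no non-zero $1$-form, and its $2$-forms are the multiples of a symplectic form;
\item each fiber of $Q$, with its boundary, is klt and has no non-zero $1$-form or $2$-form;
\item the functorial resolutions $\widehat M_i$ and $\widehat Q$ are smooth over $Z'$ and resolve each fiber.
\end{enumerate}
We write $\widehat V$ for the fiber product of $T$, the $\widehat M_i$ and $\widehat Q$.
\end{definition}

\begin{lem}\label{lem:splitting}
Every klt Calabi--Yau fibration has a splitting.
\end{lem}

\begin{proof}
It is enough to work over the generic point and spread out. Let $\overline F$ be the geometric generic fiber. Its ground field is abstractly isomorphic to $\bC$.
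\begin{steps}
\item We find a product cover of $\overline F$.

By \cite{MW21}, a projective klt Calabi--Yau pair has a quasi-\'etale cover that is the product of a rationally connected pair $(R,B_R)$ and a klt variety with trivial canonical class. Take such a cover of $\overline F$ with $\dim R$ minimal. The same theorem then shows that every quasi-\'etale cover of $R$ is rationally connected, so it has no forms of positive degree \cite[Theorem 5.1]{GKKP11}.

By \cite[Theorem 1.5]{HP19}, a quasi-\'etale cover of the second factor is a product of an abelian variety $T$, irreducible symplectic varieties $M_i$, and irreducible Calabi--Yau varieties of dimension at least three. By definition, irreducible factors acquire no new forms on quasi-\'etale covers. Let $Q$ be the product of $R$ and the Calabi--Yau factors. We call the resulting cover $F^0=T\times\prod M_i\times Q$ of $\overline F$ \textit{split}.

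The \'etale fundamental group of the smooth locus of $F^0$ is a product $\prod\Gamma_j$, with one group for each factor. Let $F'\to F^0$ be the quasi-\'etale cover given by an open subgroup $\Gamma'$. Then $\Gamma''=\prod(\Gamma'\cap\Gamma_j)$ gives a split cover $F''\to F'$. In particular $F^0$, $F'$ and $F''$ have the same forms of degrees one and two.

\item We show that the foliations $\cT_T,\cT_{M_i},\cT_Q$ that the factors induce on $F'$ are intrinsic to the pair $(F',B')$, up to the order of the $M_i$.

The vector fields of $T$ lift to $F'$. By the dimension count in Lemma \ref{lem:aut}(2), they form the Lie algebra of $\Aut^0(F',B')$, which determines $\cT_T$. Put $\cT_M=\bigoplus\cT_{M_i}$. The common kernel of the $1$-forms is $\cT_M\oplus\cT_Q$, and the common kernel of the $1$-forms and $2$-forms is $\cT_Q$. The K\"unneth formula on $F''$ gives $\Hom(\cT_M,\cT_Q)=0$, so $\cT_M$ is the only complement of $\cT_Q$ in $\cT_M\oplus\cT_Q$. The $\cT_{M_i}$ are the minimal non-zero kernels of $2$-forms on $\cT_M$.

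\item We make the cover Galois over $V_\eta$.

Let $\Lambda$ be the \'etale fundamental group of the smooth locus of $V_\eta$, and let $\Gamma\subset\Lambda$ be its geometric part. Choose $\Gamma'$ above to be normal in $\Lambda$. Then $\Lambda$ acts semilinearly on $(F',B')$ and permutes the foliations. The normal subgroups $\Gamma'\cap\Gamma_j$ of $\Gamma'$ are the images of the fundamental groups of the general leaves. So $\Lambda$ permutes them, and $\Gamma''$ is normal in $\Lambda$.

Take an open normal subgroup $\Lambda_1\subset\Lambda$ with $\Lambda_1\cap\Gamma\subset\Gamma''$. Then $\Lambda_1\Gamma''$ defines a Galois cover of $V_\eta$ that is a model of $F''$ over a finite extension of $\bC(Z)$. If $\Lambda_1$ is small enough, the product decomposition and an origin of the abelian factor are defined over this extension. By Step 2 the Galois group permutes the foliations of $F''$, so it acts on the factors.\qedhere
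\end{steps}
\end{proof}

\subsection{Active factors}\label{sec:activedef}
For the rest of this section, $(V,B_V)\to Z$ is a projective klt Calabi--Yau fibration with a splitting, and $Y$ is a resolution of $V$.

Let $\Pi$ be the orbifold fundamental group of $[Z'/G]$, an extension of $G$ by $\pi_1(Z')$. It acts on $\bH=H^1(T_z,\bQ)$ for a point $z\in Z'$. By \cite[\S4]{Del71}, this representation is semisimple and $\End(\bH)^\Pi$ is a Hodge substructure. The central idempotents of this algebra have type $(0,0)$, since a connected group of algebra automorphisms fixes them. So the isotypic components $\bH_j$ of $\bH$ are variations of Hodge structure. They are polarized, hence self-dual, and therefore
\begin{equation}\label{eq:isotypic}
\Bigl(\bigwedge\nolimits^2\bH\Bigr)^\Pi=\bigoplus_j\Bigl(\bigwedge\nolimits^2\bH_j\Bigr)^\Pi .
\end{equation}

Let $\sigma\in H^0(Y,\Omega_Y^2)$. Its pullback to the fibers of $\widehat V\to Z'$ has a flat and $G$-invariant cohomology class. This pullback is a sum of components in the spaces $\bigwedge^2\bH_j^{1,0}$ and components on the factors $M_i$.

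\begin{definition}
We call $\bH_j$, or $M_i$, \textit{active} if its component is non-zero for some $\sigma\in H^0(Y,\Omega_Y^2)$.
\end{definition}

Let $T_1$ and $T_2$ be the quotients of $T$, with connected kernels, whose first cohomology is the sum of the active and of the inactive $\bH_j$, respectively. Let $M$ and $M'$ be the products of the active and of the inactive $M_i$. Put
\[F_1=T_1\times_{Z'}M,\qquad F_2=T_2\times_{Z'}M'\times_{Z'}Q.\]
The morphism $\widetilde V\to F_1\times_{Z'}F_2$ is finite, \'etale and $G$-equivariant. Only $T$ has non-zero irregularity, so \eqref{eq:isotypic} gives
\begin{equation}\label{eq:N1}
N^1(V_\eta)_\bQ=N^1(F_{1,\eta})_\bQ^G\oplus N^1(F_{2,\eta})_\bQ^G .
\end{equation}
We write $L=L_1+L_2$ accordingly, and we call the classes in the first summand \textit{active}. A class $L$ is ample if and only if $L_1$ and $L_2$ are ample on their factors.

We may shrink $Z^\circ$, and we may replace $Z'$ by a larger Galois cover of $Z^\circ$ and enlarge $G$ accordingly. This changes neither the image of $\Pi$ in $\mathrm{GL}(\bH)$ nor \eqref{eq:N1}.

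\begin{lem}\label{lem:structure}
After such replacements, the following hold.
\begin{enumerate}
\item $M=M_0\times Z'$, and $G$ acts diagonally. Its action on $M_0$ fixes a generator $\omega$ of the canonical sheaf.
\item There is a $\Pi$-stable subspace $\bE\subset H^1(T_{1,z},\bC)$ that has type $(1,0)$ at every point of $Z'$ and carries an invariant symplectic form. An element of $\Pi$ that is trivial on $\bE$ is trivial on $H^1(T_{1,z},\bQ)$.
\item The group scheme $T_1[3]$ is constant, and $T_1$ has good reduction at every divisorial valuation of $\bC(Z')$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A general $\sigma$ has a non-zero component on every active $M_i$. Over a small ball in $Z'$, restrict $\sigma$ to the product of $M$ with a section of the other resolved factors. We get a $2$-form on the smooth locus of $M\to Z'$ that is symplectic on the fibers. Each vector field on the ball has a unique lift orthogonal to the fibers, and this lift extends over $M$ by normality. Since $M\to Z'$ is proper, the flows trivialize it over the ball.

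Let $M_0$ be a fiber. It has no $1$-forms and hence no vector fields, so its Picard group and its automorphism group are discrete. Thus all fibers are isomorphic to $M_0$ as polarized varieties, and the scheme of polarized isomorphisms is quasi-finite and surjective over $Z'$. This gives $M=M_0\times Z'$ after a replacement. The action of $G$ is diagonal because $\Aut(M_0)$ is discrete. The form that $\sigma$ induces on $M_0\times\{z\}$ has constant class, so it is independent of $z$ and $G$-invariant. Let $\omega$ be its top power.

(2) For each active $\bH_j$, choose a non-zero component $\sigma_j$. Let $\bE_j\subset\bH_{j,\bC}$ be the smallest subspace with $\sigma_j\in\bigwedge^2\bE_j$. It is $\Pi$-stable and of type $(1,0)$ everywhere, and $\sigma_j$ is non-degenerate on it. The image of $\bQ[\Pi]$ in $\End(\bH_j)$ is a simple algebra, so it acts faithfully on $\bE_j$. Take $\bE=\bigoplus\bE_j$.

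(3) We make $T_1[3]$ constant by enlarging $Z'$. Let $\gamma$ be the local monodromy at a divisorial valuation. Some power of $\gamma$ is unipotent. The polarization is a definite invariant Hermitian form on $\bE$, so this power is trivial on $\bE$, and hence on $H^1(T_{1,z},\bQ)$. Thus $\gamma$ has finite order and is trivial modulo $3$, so it is trivial. Good reduction follows from the criterion of N\'eron--Ogg--Shafarevich.
\end{proof}

For $g\in G$, let $g_{\rm lin}$ be the linear part of its action on $T_1$: it differs from $g$ by a translation and preserves the zero section. Let $G_0\subset G$ be the normal subgroup of those $g$ for which $g$ is trivial on $M_0$ and $g_{\rm lin}$ is trivial on $T_1[3](Z')$. For a vertical modification $(X,B)$, let $X_1$ be the normalization of $X$ in $\bC(\widetilde V)^{G_0}$.

\begin{lem}\label{lem:inertia}
The cover $X_1\to X$ is quasi-\'etale.
\end{lem}

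\begin{proof}
Horizontal divisors are unramified, so let $P$ be a vertical prime divisor on $X$. Let $w$ be a normalized valuation of $\bC(\widetilde V)$ above $P$. Let $g\in G$ generate its inertia group, of order $e$. We must show that $g\in G_0$. We will use that $g$ acts trivially on the residue field of $w$, and that $e$ divides $w(x)$ for every $g$-invariant function $x$.
\begin{steps}
\item We derive an inequality from the log discrepancy of $P$.

As $P$ is vertical, $w$ restricts to non-trivial divisorial valuations of $\bC(Z')$ and $\bC(F_2)$. Let $R\subset R_2$ be their rings. Let $\cT$ be the abelian scheme over $R$ extending $T_1$, and let $\widehat M_0$ be an equivariant resolution of $M_0$. Then $g$ acts on
\[\cG=(\cT\times_R\Spec R_2)\times\widehat M_0 ,\]
which is smooth and projective over $R_2$, with function field $\bC(F_1\times_{Z'}F_2)$. Let $\cG_0$ be its special fiber, let $\xi\in\cG_0$ be the center of $w$, and let $E\ge0$ be the divisor of $\omega$ on $\widehat M_0$, pulled back to $\cG$.

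Choose $\Omega$ as in \eqref{eq:aOmega} near the generic point of the image of $P$ in $Z$. Its pullback to $\widetilde V$ is invariant under the translations of $T$, so it descends to $\bC(\cG)$. The boundary comes from $Q$, and therefore
\[\tfrac1m\Div_\cG(\Omega)=E+(a_0-1)\cG_0,\qquad a_0=a_\Omega(\ord_{\cG_0}).\]
Here $a_0>0$, because $(X,B)$ is klt and $\cG_0$ has the same center on $Z$ as $P$. Suppose that $x_1,\dots,x_c$ vanish at $\xi$ and that $\cG_0+\sum\Div(x_i)$ has simple normal crossings there. Then this divisor is an lc boundary, and we obtain
\begin{equation}\label{eq:age}
e\ \ge\ e\cdot a(P,X,B)=a_\Omega(w)\ >\ w(E)+\sum w(x_i).
\end{equation}
The first inequality holds because $B\ge0$.

\item We show that $g$ is trivial on $M_0$.

Consider the center of $w$ on $\widehat M_0$. The element $g$ fixes it and acts trivially on its residue field. Choose a regular system of parameters $x_1,\dots,x_c$ there consisting of eigenfunctions of $g$. Choose invariant lifts $y_1,y_2,\dots$ of a transcendence basis of the residue field, and write $\omega=\phi\,dx\wedge dy$. Since $\omega$ is invariant, so is $\phi x_1\cdots x_c$. If $g$ is non-trivial on $M_0$, then $c\ge1$. In that case $w(E)+\sum w(x_i)$ is a positive multiple of $e$, contradicting \eqref{eq:age}.

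\item We show that $g_{\rm lin}$ is trivial on the special fiber $\cT_0$, and hence on the $3$-torsion.

Realize $R$ by a divisor, fixed pointwise by $g$, on a smooth model of $Z'$. Spread out $\cT$ near a general point $z_0$ of this divisor. A short path from a nearby point $z$ to $gz$ gives an element of $\Pi$, which acts on $H^1(T_{1,z})=H^1(\cT_{z_0})$ as $g_{\rm lin}$ does. By continuity, $\bE\subset H^{1,0}(\cT_{z_0})$.

Suppose that $g_{\rm lin}$ is non-trivial on $\cT_0$. By Lemma \ref{lem:structure}(2), it acts on $\bE$ by a non-trivial symplectic map of finite order. So $H^0(\cT_0,\Omega^1)$ contains two independent eigenvectors with eigenvalues $\lambda$ and $\lambda^{-1}$, where $\lambda\ne1$. Let $\mathfrak m$ be the maximal ideal of $\cO_{\cG_0,\xi}$ and let $k_2$ be the residue field of $R_2$. In the exact sequence
\[0\to\mathfrak m/\mathfrak m^2\to\Omega^1_{\cG_0/k_2}\otimes k(\xi)\to\Omega^1_{k(\xi)/k_2}\to0,\]
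$g$ is trivial on the last term. Hence both eigenvectors lie in $\mathfrak m/\mathfrak m^2$. Lift them to eigenfunctions $x_1,x_2\in\cO_{\cG,\xi}$. Then $x_1x_2$ is invariant, so $w(x_1)+w(x_2)\ge e$. This contradicts \eqref{eq:age}.\qedhere
\end{steps}
\end{proof}

\subsection{Extension of active classes}

\begin{prop}\label{prop:active}
Let $u\in N^1(V_\eta)_\bQ$ be active. One can attach to each vertical modification $X$ a $\bQ$-Cartier $\bQ$-divisor $D_X$, with class $u$ on the generic fiber, so that $D_X\sim_\bQ\pi^*D_{X'}$ whenever the map $\pi\colon X\dashrightarrow X'$ between two vertical modifications is a morphism.
\end{prop}

\begin{proof}
By Lemma \ref{lem:inertia}, the crepant pullback $(X_1,B_1)$ of $(X,B)$ is a klt pair.
\begin{steps}
\item We show that the rational map $\mu\colon X_1\dashrightarrow M_0$ is a morphism.

Since $G_0$ is trivial on $M_0$, we have $\widetilde V/G_0=M_0\times V_2$ for some variety $V_2$. After shrinking $Z^\circ$, this is an open subset of $X_1$. Let $Y_2$ be a smooth projective model of $V_2$ with a morphism to $Z$. The crepant transform of $B_1$ on $\widehat M_0\times Y_2$ has the form
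\[-\Div(\omega)\times Y_2+\widehat M_0\times B_2 .\]
Blowing up $Y_2$, we may assume that the positive part of $B_2$ has smooth support. Its coefficients are less than one. So every divisor exceptional over $\widehat M_0\times Y_2$ has log discrepancy greater than one. Thus $\phi\colon\widehat M_0\times Y_2\dashrightarrow X_1$ extracts no divisor.

It follows that $\phi$ is given by a complete linear system, namely that of the pullback of a very ample divisor on $X_1$. As $H^1(\widehat M_0,\cO)=0$, its line bundle is an exterior tensor product. By the K\"unneth formula, $X_1\cong M_0'\times X_2$ and $\phi$ is a product of birational maps $\widehat M_0\dashrightarrow M_0'$ and $Y_2\dashrightarrow X_2$. Since $M_0\times V_2\to X_1$ is an open immersion, $M_0\dashrightarrow M_0'$ is an isomorphism. Hence $\mu$ is the first projection.

\item We construct an abelian scheme over $X_1$ with a section.

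Choose a polarization of $T_1$ invariant under all $g_{\rm lin}$. Let $\cU\to\cA$ be the universal polarized abelian scheme of this type with a level $3$ structure. The classifying map $c\colon T_1\to\cU$ satisfies $c\circ g_{\rm lin}=c$ for $g\in G_0$. Define
\[\tau\colon T_1\to T_1,\qquad\tau(x)=\sum_{g\in G_0}g_{\rm lin}^{-1}(gx).\]
This is multiplication by $|G_0|$ followed by a translation, and $\tau(gx)=g_{\rm lin}\tau(x)$ for $g\in G_0$. So $c\circ\tau$ is $G_0$-invariant and defines a rational map $\alpha\colon X_1\dashrightarrow\cU$.

The closure of the image of $Z'$ in $\cA$ is complete. Otherwise some divisor over a compactification of $Z'$ would map to the boundary of a compactification of $\cA$, against Lemma \ref{lem:structure}(3). So $\alpha$ maps into a projective subvariety of $\cU$. The variety $\cU$ contains no rational curve, because its universal cover is the product of a Siegel space and a vector space. The fibers of a resolution of a klt pair are rationally chain connected \cite{HM07}. Hence $\alpha$ is a morphism. It gives an abelian scheme $\cT_X\to X_1$ and a section $s$.

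\item We construct $D_X$.

Write $u=u_T+u_M$, with $G$-invariant classes on $T_1$ and $M_0$. After scaling, $u_T$ is the class of a line bundle and gives a $G$-equivariant homomorphism $T_1\to T_1^\vee$. This descends to the generic fiber of $\cT_X$. Since $X_1$ is normal, it extends to $\varphi\colon\cT_X\to\cT_X^\vee$ by \cite[Proposition I.2.7]{FC90}. Let $D_T$ be the pullback of the Poincar\'e bundle by $(s,\varphi\circ s)$. On the generic fiber of $\widetilde V$, its class is $2\tau^*u_T=2|G_0|^2u_T$.

Fix a $\bQ$-Cartier divisor $D_M$ on $M_0$ of class $u_M$. Let $D_X$ be the pushforward to $X$ of
\[\frac1{[G:G_0]}\Bigl(\mu^*D_M+\frac1{2|G_0|^2}D_T\Bigr).\]
It is $\bQ$-Cartier, and its class on the generic fiber is $u$. A morphism $X\to X'$ lifts to an equivariant morphism $X_1\to X_1'$ that commutes with $\mu$ and $\alpha$. This gives the compatibility.\qedhere
\end{steps}
\end{proof}

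\begin{cor}\label{cor:exchange}
Let $L$ be a relatively ample $\bQ$-divisor on a vertical modification $X$, and let $J\in N^1(V_\eta)_\bQ$ be ample. Then $X$ carries a relatively ample $\bQ$-divisor $L'$ whose class on the generic fiber is $J_1+L_2$. If $n=\dim F$, then
\begin{equation}\label{eq:volumes}
(L'+J)^n\le2^n(L+J)^n\qquad\text{and}\qquad (L')^n\ge\frac{L^n\cdot J^n}{(L+J)^n}.
\end{equation}
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:active} to $u=J_1-L_1$. The divisors $L+tD_X$ with $0\le t\le1$ are ample on the generic fiber. Suppose that one of them is not ample over $Z$, and take the least such $t$. Then $L+tD_X$ is nef and big over $Z$. By (M2) it defines a contraction $\pi\colon X\to X'$, which is not an isomorphism, and $X'$ is a vertical modification. A curve contracted by $\pi$ has degree zero against $L+tD_X$ and against $D_X\sim_\bQ\pi^*D_{X'}$. This contradicts the ampleness of $L$. So $L'=L+D_X$ is ample over $Z$.

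The class $2(L+J)-(L'+J)$ is nef on the generic fiber, which gives the first inequality. Computing on $F_1\times_{Z'}F_2$, we find
\[(J_1+L_2)^n\cdot(L_1+J_2)^n=L^n\cdot J^n .\]
Since $(L_1+J_2)^n\le(L+J)^n$, the second inequality follows.
\end{proof}

\section{Deformation of vertical modifications}\label{sec:deform}

We prove Theorem \ref{thm:deform} in the following more precise form.

\begin{thm}\label{thm:deform2}
Let $(\cV,\cB)\to\cZ$ be a klt Calabi--Yau fibration of relative dimension $n$, let $\cZ\to S$ be a contraction, and let $\cJ$ be a divisor on $\cV$ that is $\bQ$-Cartier and ample on $\cV_\eta$. After replacing $S$ by a finite \'etale cover of a dense open subset, the following holds.

Let $s\in S$ be a closed point, put $J=\cJ|_{\cV_s}$, and let $(X,B)$ be a vertical modification of $(\cV_s,\cB_s)\to\cZ_s$ with a relatively ample $\bQ$-divisor $L$. Then there is a vertical modification $(\cX,\cB_\cX)$ of $(\cV,\cB)$, flat over $S$, whose fiber over $s$ is $(X,B)$. It carries a relatively ample $\bQ$-divisor $\cL$ with
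\[(\cL+\cJ)^n\le2^n(L+J)^n\qquad\text{and}\qquad\cL^n\ge\frac{L^n\cdot J^n}{(L+J)^n}.\]
\end{thm}

\subsection{Preparation of the family}
Choose a splitting of $\cV\to\cZ$, with cover $\cZ'\to\cZ^\circ$. Replace $\bC(S)$ by its algebraic closure in $\bC(\cZ')$, and $G$ by the subgroup fixing this field. Next choose a terminal model and a log resolution over the geometric generic point of $S$, and spread them out. After a finite base change and shrinking $S$ and $\cZ^\circ$, we have the following.
\begin{enumerate}[label=(F\arabic*)]
\item $S$ is smooth. There are a terminal model $\cW\to\cV$ and a log resolution $\cY\to\cW$ that is log smooth over $S$. The fibers $\cV_s$ and $\cW_s$ are klt Calabi--Yau fibrations over $\cZ_s$. The pair $(\cW_s,\cB_{\cW,s})$ is terminal, and $\cY_s\to\cW_s$ is a resolution on which the exceptional divisors of $\cY\to\cW$ remain exceptional.
\item Divisors on $\cY$ span the N\'eron--Severi group of the geometric generic fiber of $\cY\to S$.
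\item $\cZ'\to S$ is smooth, surjective and topologically locally trivial with connected fibers. The splitting restricts to a splitting of each $\cV_s\to\cZ_s$.
\item Over $\cZ^\circ$, the morphism $g\colon\cY\to\cZ$ is smooth, $\cW$ and $\cV$ are flat, and $\cJ$ is relatively ample. Some resolution of the map $\widehat\cV\dashrightarrow\cY$ is smooth over $\cZ'$ and is birational to $\widehat\cV$ on every fiber.
\item $\cZ$ is a finite union of locally closed strata, smooth over $S$, on each of which $R^2g_*\bQ$ is locally constant.
\end{enumerate}
The fibers $\cW_s$ need not be $\bQ$-factorial, and the Picard number of $\cY_s$ may jump.

\subsection{Extension of divisors}
For $t\in S$, let $\sK_t\subset H^2(\cY_t,\bQ)$ be the kernel of restriction to a fiber of $g$ over $\cZ_t^\circ$. These kernels form a variation of Hodge structure. For $t$ near a given point $s$, we identify $H^2(\cY_t,\bQ)$ with $H^2(\cY_s,\bQ)$. We write $\ell^{2,0}_t$ for the $(2,0)$-part of a class $\ell$ at $t$.

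\begin{lem}\label{lem:Hodge}
Let $D$ be a $\bQ$-divisor on $\cY_s$ with class $\ell$. Assume that $\ell_t^{2,0}\in\sK_{t,\bC}$ for all $t$ near $s$. Then there is a $\bQ$-divisor $\cD$ on $\cY$ with $\cD|_{\cY_s}\equiv D$ over $\cZ_s$.
\end{lem}

\begin{proof}
\begin{steps}
\item We show that $\sK_t^{0,2}$ restricts to zero in $H^2(\cY_z,\bC)$, for every $t$ and every $z\in\cZ_t$.

Since $\cV_t$ has rational singularities, $R^2g_{t*}\cO_{\cY_t}$ is the second direct image of $\cO_{\cV_t}$. This sheaf is torsion-free by \cite[Corollary 10.15]{Kol95}, because $(\cV_t,\cB_t)$ is klt and $K_{\cV_t}+\cB_t$ is a pullback from $\cZ_t$. An element of $\sK_t^{0,2}\subset H^2(\cY_t,\cO)$ gives a section of this sheaf that vanishes on $\cZ_t^\circ$, hence everywhere. So it vanishes in $H^2(\cY_z,\cO)$, and therefore in $\Gr_F^0H^2(\cY_z,\bC)$. Restriction is a morphism of mixed Hodge structures. By strictness, the image of $\sK_t$ has no $(0,2)$-part.

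\item We decompose $\ell$.

Let $\sN\subset H^2(\cY_s,\bQ)$ consist of the classes that have type $(1,1)$ at all points near $s$. Looking at a very general such point and using (F2), we see that every class in $\sN$ comes from a $\bQ$-divisor on $\cY$. Fix a flat rational polarization of $H^2$, and write
\[H^2(\cY_s,\bQ)=\sK^\perp\oplus(\sK\cap\sN)\oplus\sK',\]
where $\sK'$ is the orthogonal complement of $\sK\cap\sN$ in $\sK$. This is a decomposition of Hodge structures at all points near $s$. By assumption, the component of $\ell$ in $\sK^\perp$ has no $(2,0)$-part at these points, so it lies in $\sN$.

It remains to show that $\sK'$ has degree zero on each curve $C\subset\cY_z$ with $z\in\cZ_s$. By (F5), there is a local holomorphic section $t\mapsto z(t)$ through $z$ inside its stratum. The kernel of $H^2(\cY_t)\to H^2(\cY_{z(t)})$ is then independent of $t$. By Step 1, it contains $\sK_t^{0,2}$ for all $t$ near $s$. So the rational linear form $\alpha\mapsto\alpha\cdot C$ on $\sK$ kills all these subspaces. It is therefore the pairing with an element of $\sK\cap\sN$, and it vanishes on $\sK'$.\qedhere
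\end{steps}
\end{proof}

\subsection{Ample models in the family}

\begin{lem}\label{lem:MMP}
Let $\cL$ be a $\bQ$-divisor on $\cW$ that is big over $\cZ$, with ample model $\cX$. Assume that $\cL|_{\cW_s}$ is big and movable over $\cZ_s$. Then $\cX$ is flat over $S$, and $\cX_s$ is the ample model of $\cL|_{\cW_s}$. Moreover, $(\cX_s,\cB_{\cX,s})$ is a crepant model of $(\cW_s,\cB_{\cW,s})$.
\end{lem}

\begin{proof}
\begin{steps}
\item Let $(\cW',\cB')$ be a crepant model such that $\cW\dashrightarrow\cW'$ is an isomorphism at the generic point of $\cW_s$. We describe its fiber over $s$.

By (F1), adding to $\cB'$ the pullback of any simple normal crossing divisor on $S$ gives an lc pair. By \cite[Corollary 4.55]{Kol23}, $(\cW',\cB')\to S$ is locally stable. That is, it is flat and its fibers are slc pairs.

Add the pullbacks of coordinate hyperplanes at $s$. On $\cY$, every lc place over $s$ has center $\cY_s$. So on $\cW'$ there is only one lc center over $s$. An intersection of lc centers is a union of lc centers, and minimal lc centers are normal \cite[Theorem 9.1]{Fuj11}. Hence $\cW'_s$ is irreducible and normal. Restricting the equality of log canonical divisors on a common resolution, we see that $(\cW_s',\cB_s')$ is a crepant model of $(\cW_s,\cB_{\cW,s})$. The latter pair is terminal, so $\cW_s\dashrightarrow\cW_s'$ extracts no divisor.

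\item We run an $\cL$-MMP $\cW=\cW^0\dashrightarrow\cdots\dashrightarrow\cW^k$ over $\cZ$.

We claim that $\cW\dashrightarrow\cW^i$ and its inverse are isomorphisms at all points of codimension at most one of the fibers over $s$. Assume this for $i$. Then $\cL^i|_{\cW_s^i}$ is the strict transform of $\cL|_{\cW_s}$, so it is movable. The curves in $\cW^i_s$ contracted at the next step are negative against it, so they lie in its stable base locus. Hence that step is an isomorphism at the points of codimension at most one of $\cW_s^i$. Step 1 now gives the claim for $i+1$.

Thus $\cL^k|_{\cW_s^k}$ is semi-ample and big over $\cZ_s$, and it has the same ample model as $\cL|_{\cW_s}$. By bigness, $\cW^k\to\cX$ is an isomorphism at the generic point of $\cW^k_s$, so Step 1 applies to $\cX$. The morphism $\cW^k_s\to\cX_s$ is birational with normal target, and $\cL^k|_{\cW^k_s}$ is the pullback of a relatively ample divisor. So $\cX_s$ is the ample model.\qedhere
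\end{steps}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deform2}]
\begin{steps}
\item We choose a polarization of $X$ that extends.

Apply \S\ref{sec:activedef} to $\cV_s\to\cZ_s$, and let $L'$ be given by Corollary \ref{cor:exchange}. By (M1), $\cY_s\dashrightarrow X$ extracts no divisor. Let $\cJ_\cY$ be the closure of the pullback of $\cJ|_{\cV_\eta}$, and let $\ell$ be the class of $L'_{\cY_s}-\cJ_\cY|_{\cY_s}$. We check that $\ell$ satisfies the hypothesis of Lemma \ref{lem:Hodge}.

Choose a local section $t\mapsto z(t)$ of $\cZ'\to S$ through a general point of $\cZ_s'$. By (F4), pullback along $\widehat\cV\dashrightarrow\cY$ gives a morphism of variations of Hodge structure
\[\theta_t\colon H^2(\cY_t,\bQ)\to H^2(\widehat\cV_{z(t)},\bQ).\]
By (F3), the monodromy group on $\bH=H^1(T_{z(t)},\bQ)$ is locally independent of $t$. So the components $\bH_j$ defined at $s$ remain isotypic components, and hence Hodge substructures, at nearby points. Let $\bH'$ be the sum of those that are inactive at $s$. The K\"unneth formula gives a direct summand
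\[\mathsf I_t=\bigwedge\nolimits^2\bH'\ \oplus\bigoplus_{M_i\text{ inactive at }s}H^2(\widehat M_{i,z(t)})\ \oplus\ H^2(\widehat Q_{z(t)})\]
of the target of $\theta_t$. Let $\theta_t'$ be the component of $\theta_t$ in it.

By the definition of active factors, $\theta_s'$ kills $H^{2,0}(\cY_s)$. The image of a morphism of variations has constant Hodge numbers, so $\theta_t'$ kills $H^{2,0}(\cY_t)$ for all $t$ near $s$. On the other hand, $\theta_s(\ell)=L_2-J_2$ lies in $\mathsf I_s$. Hence $\theta_t(\ell)\in\mathsf I_t$, and
\[\theta_t(\ell_t^{2,0})=\theta_t'(\ell_t^{2,0})=0 .\]
So the $2$-form $\ell^{2,0}_t$ vanishes on a fiber of $g$ over $\cZ_t^\circ$, as required.

Lemma \ref{lem:Hodge} now gives a $\bQ$-divisor $\cD$ on $\cY$ with $\cD|_{\cY_s}\equiv L'_{\cY_s}$ over $\cZ_s$. By (M3), we may change $L'$ within its numerical class over $\cZ_s$ so that $\cD|_{\cY_s}\sim_\bQ L'_{\cY_s}$. Let $\cL$ be the pushforward of $\cD$ to $\cW$. By (F1), $\cL|_{\cW_s}\sim_\bQ L'_{\cW_s}$. This divisor is big and movable over $\cZ_s$, with ample model $X$.

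\item We study $\cL$ on the generic fiber.

Let $z\in\cZ_s^\circ$ be general. The divisors $\cL$ and $\cJ$ on $\cW_z$ are pullbacks of ample classes on $\cV_z$. So there is $c>0$ such that $c\cL-\cJ$ and $c\cJ-\cL$ are nef on $\cW_z$. They are then nef on the generic fiber $\cW_\eta$ of $\cW\to\cZ$. Hence $\cL$ is numerically trivial over $\cV_\eta$. By (M3) it descends to $\cV_\eta$, and it is ample there.

Therefore $\cL$ is big over $\cZ$, and its ample model $\cX$ is a vertical modification of $\cV$. By Lemma \ref{lem:MMP}, $\cX$ is flat over $S$ and its fiber over $s$ is $(X,B)$. By (F4), intersection numbers on $\cW_\eta$ and on $\cW_z$ agree. So the two inequalities follow from \eqref{eq:volumes}.\qedhere
\end{steps}
\end{proof}

\section{Generically polarized log Calabi--Yau fibrations}\label{sec:proofs}

\subsection{From the general fiber to the generic fiber}

\begin{lem}\label{lem:descent}
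Under conditions \textup{(1)} and \textup{(2)} of Theorem \ref{thm:criterion}, $X_\eta$ carries an ample Cartier divisor $A$ with $(L+A)^n\le v'$. Here $n=\dim F$, and $v'$ depends only on $d,\Phi,v$.
\end{lem}

\begin{proof}
We may assume $n>0$. A very general fiber is isomorphic as a scheme to the geometric generic fiber $\overline F$, compatibly with $B$ and $L$. So we regard $A_F$ as a divisor on $\overline F$. By Theorem \ref{thm:Birkar}, $(\overline F,B_{\overline F})$ is log bounded and $P=mA_F$ is very ample of bounded degree.

The group $\NS(\overline F)$ has bounded rank and torsion. By Minkowski's theorem, its finite groups of automorphisms have bounded order. Hence the class $\lambda$ of $P$ is Galois invariant over an extension of $\bC(Z)$ of bounded degree. We claim that $\lambda$ is represented by a line bundle over an extension $k'$ of bounded degree.

If $h^1(\overline F,\cO)=0$, then the isomorphism class of $P$ is invariant. The system $|P|$ descends to a Severi--Brauer variety of bounded dimension. This has a point of bounded degree, which proves the claim.

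Otherwise there is a multisection of bounded degree, so we may assume that $X_\eta$ has a rational point $x$. Let $o\colon\sA\to X_\eta$ be its orbit map under $\sA=\Aut^0(X_\eta,B_\eta)$. Stabilizers are affine and proper, so $o$ is finite. Since $o^*\circ\varphi_P=\varphi_{o^*P}$, Lemma \ref{lem:aut}(2) shows that
\[o^*\colon\Pic^0(\overline F)\to\Pic^0(\sA)\]
is an isogeny. It does not depend on $x$. In a family of pairs it spreads out over a dense open subset of the base, so its degree is bounded by Noetherian induction. The class $o^*\lambda$ contains exactly $4^{\dim\sA}$ symmetric line bundles. Hence the line bundles of class $\lambda$ with symmetric pullback form a non-empty Galois stable set of bounded size. One of them is invariant over an extension $k'$ of bounded degree. It is defined over $k'$ because $X_\eta$ has a rational point. This proves the claim.

Let $A$ be the norm of this line bundle from $k'$ to $\bC(Z)$. Its class is a sum of boundedly many Galois conjugates of $\lambda$. Since $L$ is invariant, each conjugate has degree at most $mv$ against $L^{n-1}$. So $(L+A)\cdot L^{n-1}$ is bounded. As $L^n\ge1$, the Khovanskii--Teissier inequality gives
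\[(L+A)^n\le\bigl((L+A)\cdot L^{n-1}\bigr)^n.\qedhere\]
\end{proof}

\subsection{Reduction to finitely many families}

\begin{prop}\label{prop:families}
Fix $d,\Phi,v,r,\epsilon$. There are $l\in\bN$ and finitely many families
\[(\cV,\cB)\to\cZ\subset\bP^e\times S\]
with divisors $\cJ$, satisfying \textup{(F1)--(F5)} and hence the conclusion of Theorem \ref{thm:deform2}, with the following property. Every generically $v$-polarized $(d,\Phi,r,\epsilon)$-log Calabi--Yau fibration is a vertical modification of a fiber $(\cV_s,\cB_s)\to\cZ_s$, and $\cJ|_{\cV_s}\equiv lA$ on the generic fiber.
\end{prop}

\begin{proof}
Take the closure of the pullback of $A$ in a small $\bQ$-factorialization of $X$, and let $X^a$ be its ample model over $Z$. This is a vertical modification of $X$, with coefficients in $\Phi$, on which $A$ extends to a relatively ample integral divisor. Apply Theorem \ref{thm:JJZ} to $X^a$. We get a crepant model $(V,B_V)$ and a divisor $J$ with bounded support. Discard the vertical components of $J$. The remaining coefficients are bounded, because $mA$ is very ample by Theorem \ref{thm:Birkar} and $J$ has bounded degree against it.

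The morphisms $V\to Z$ are bounded as well. As in \cite[\S5]{JJZ25}, the data $(V,B_V)\to Z$ and $J$ are therefore fibers of finitely many families whose total spaces are klt Calabi--Yau fibrations; see \cite[Lemma 2.10]{Zhu26} for details. By Noetherian induction, we may assume that the parameter space $S$ is irreducible and that the points which occur are dense in it. We are then free to replace $S$ by a finite \'etale cover of a dense open subset.

Pass to a small $\bQ$-factorialization of the total space. By Theorem \ref{thm:Birkar}(1), the system $|m\cJ|$ is birational on the fibers over a dense subset of $\cZ$. By generic base change, $\cJ$ is big over $\cZ$. Let $\cV$ be its ample model. After shrinking $S$, each $\cV_s$ is the ample model of $J$ over $\cZ_s$. Since $J\equiv lA$ on the generic fiber, the generic fiber of $\cV_s$ is $X_\eta$. Thus $X$ is a vertical modification of $\cV_s$. One more replacement of $S$ gives (F1)--(F5).
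\end{proof}

\subsection{Boundedness}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Take $A$ and $v'$ from Lemma \ref{lem:descent}. The fibration is then generically $v'$-polarized. After a small perturbation, $L$ is a relatively ample $\bQ$-divisor with $L^n\ge1$ and $(L+A)^n\le2v'$. By Proposition \ref{prop:families}, we may assume that $X$ is a vertical modification of a fiber of one fixed family $(\cV,\cB)\to\cZ\to S$. We have $J^n=\cJ^n$ and $(L+J)^n\le2l^nv'$.

By Theorem \ref{thm:deform2}, $(X,B)$ is a fiber of a vertical modification $\cX$ of $\cV$ with a relatively ample divisor $\cL$ such that
\[\cL^n\ge c\qquad\text{and}\qquad(\cL+\cJ)^n\le C,\]
where $c,C>0$ do not depend on $X$. The nef classes satisfying these inequalities form a compact subset of the big cone of $\cV_\eta$. This subset lies in a cone spanned by finitely many big Cartier divisors. By Proposition \ref{prop:finite}, there are only finitely many possibilities for $(\cX,\cB_\cX)\to\cZ$. This proves boundedness.

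For the converse, take $L$ to be the restriction of a relatively very ample divisor on the bounding family, and put $A_F=L|_F$. A general linear section of $X_\eta$ gives a multisection of bounded degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
In case (1), take any relatively ample $\bR$-divisor $L$ with $L^n=1$. It is numerically proportional to $A$ on $X_\eta$, so $(L+A)^n\le(1+v^{1/n})^n$. Hence Theorem \ref{thm:criterion} applies.

In the other cases, Proposition \ref{prop:families} and Theorem \ref{thm:deform2} show that $(X,B)$ is a fiber of a vertical modification of one of finitely many fibrations $(\cV,\cB)\to\cZ$. By (F3) and (F4), the general fiber of $\cV\to\cZ$ is a deformation of $F$. So it satisfies the same condition (2), (3) or (4). By Corollary \ref{cor:finite}, $(\cV,\cB)$ has finitely many vertical modifications up to isomorphism.
\end{proof}

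\begin{proof}[Proof of Theorem \ref{thm:equivalence}]
If (C) holds in relative dimension $n$, then (1) follows from Corollary \ref{cor:finite}(1), as in the previous proof.

Assume (1), and fix a projective klt Calabi--Yau fibration. Its log discrepancies in $(0,1]$ take finitely many values. So all its vertical modifications are generically polarized with the same $d,\Phi,v,r,\epsilon$, and (2) follows.

Assume (2), and let $(\cV,\cB)\to\cZ$ be one of the families in Proposition \ref{prop:families}. Compactify $\cY\to\cZ$ to a contraction $\overline\cY\to\overline\cZ_0$ of projective varieties, so that $\overline\cY$ and the closure $\Gamma$ of the positive part of $\cB_\cY$ are log smooth. The klt pair $(\overline\cY,\Gamma)$ has the good minimal model $\cW$ over $\cZ$. By \cite[Theorem 1.1]{HX13}, it has a good minimal model $\overline\cW$ over $\overline\cZ_0$. Its ample model $\overline\cZ$ contains $\cZ$ as an open subset. Thus $\overline\cW\to\overline\cZ$ is a projective klt Calabi--Yau fibration, and over $\cZ$ it is isomorphic to $\cW$ in codimension one.

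Let $\cX$ be a vertical modification of $\cV$ with a relatively ample divisor $\cL$. The ample model over $\overline\cZ$ of the closure of the pullback of $\cL$ in $\overline\cW$ compactifies $\cX$. All these compactifications are vertical modifications of one another. By (2), each has a relatively ample Cartier divisor of uniformly bounded volume on the generic fiber.

Now write $X=\cX_s$ as in Theorem \ref{thm:deform2}. Since $\cX$ is flat over $S$, the morphism $\cX\to\cZ$ is flat over a general point of $\cZ_s$. So $X$ has a relatively ample Cartier divisor of bounded volume on $F$, and Theorem \ref{thm:criterion} gives (1).
\end{proof}

\section{Good minimal models}\label{sec:minimal}

\begin{proof}[Proof of Corollary \ref{cor:minimal}]
Let $(X^a,B^a)$ be the ample model of the polarization, as in the proof of Proposition \ref{prop:families}. It satisfies the hypotheses of \cite[Corollary 1.8]{JJZ25}. Write $K_X+B\sim_\bQ f^*N$. The proof of that corollary, in \cite[\S6]{JJZ25}, shows two things:
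\begin{itemize}
\item the log discrepancies of $(X^a,B^a)$ that are less than one lie in a fixed finite set, and
\item there is a very ample divisor $H\sim_\bQ pN$ for a fixed $p\in\bN$.
\end{itemize}
The pair $(X,B)$ has the same log discrepancies. So $(X,B)\to(Z,H)$ is a generically $v$-polarized $(d,\Phi',p^du,\epsilon)$-log Calabi--Yau fibration, for a fixed finite set $\Phi'$ and a fixed $\epsilon>0$. Theorem \ref{thm:generic} gives the result.

If $\kappa(K_X+B)=d-1$, then $X_\eta$ is a smooth curve. A multisection of degree at most $v$ is an ample divisor of volume at most $v$ on it.
\end{proof}

\end{document}
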